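\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\vx}{\mathbf x}
\newcommand{\ve}{\mathbf e}
\newcommand{\vI}{\mathbf I}
\newcommand{\vN}{\mathbf N}
\newcommand{\bt}{\boldsymbol\tau}
\newcommand{\dimH}{\dim_{\rm H}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\irr}{{\rm irr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{thmBSB}{Theorem BSB}
\newtheorem*{thmBBB}{Theorem BBB}
\newtheorem*{thmMTP}{Theorem MTP}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

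\title{The Baker--Schmidt problem for polynomials\\ that are small at several points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the points $(x_1,\dots,x_k)\in\R^k$ for which $\max_i|P(x_i)|<H(P)^{-w}$
holds for infinitely many integer polynomials $P$ of degree at most $n$.
Beresnevich, Bernik and Budarina showed that their Hausdorff dimension is at least
$(n+1)/(w+1)$ and left the matching upper bound open. We prove this upper bound for
all $k$, $n$ and $w$ when $P$ is required to be irreducible, and we allow arbitrary
monotonic approximating functions in the $k$ coordinates. Without irreducibility
the bound holds in an explicit range above the Dirichlet exponent, but it is false in
general. For instance, if $k\ge2$, $n\ge6$ and $w$ is large, then the dimension
equals $\lfloor (n+1)^2/4\rfloor/(w+1)$. We also find the dimension of the
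exceptional set in Sprind\v zuk's problem on the product $|P(x_1)\cdots P(x_k)|$.
\end{abstract}

\section{Introduction}

We begin with the classical theory of small values of integer polynomials. Let
$n\ge k\ge1$ be integers. Write $\cP_n$ for the set of non-zero integer polynomials
of degree at most $n$, and $H(P)$ for the largest modulus of a coefficient of $P$.
Let $\Psi=(\psi_1,\dots,\psi_k)$, where each $\psi_i:[1,\infty)\to(0,\infty)$ is
non-increasing. Denote by $W_n(\Psi)$ the set of $\vx=(x_1,\dots,x_k)\in\R^k$ such that
\begin{equation}\label{main}
|P(x_i)|<\psi_i(H(P))\qquad(1\le i\le k)
\end{equation}
for infinitely many $P\in\cP_n$. When $\psi_i(H)=H^{-w}$ for all $i$, we denote this
set by $W_{n,k}(w)$.

For $k=1$ its dimension is known. The lower bound below is due to Baker \& Schmidt
\cite{BS}. They conjectured the upper bound, which was proved by Bernik \cite{B83}.

\begin{thmBSB}
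If $w\ge n$, then $\dimH W_{n,1}(w)=(n+1)/(w+1)$.
\end{thmBSB}

The case $k\ge2$ goes back to Sprind\v zuk and his question on approximating several
real numbers by conjugate algebraic numbers. Let $W^\times_{n,k}(w)$ be the set of
$\vx\in\R^k$ with
\[
|P(x_1)\cdots P(x_k)|<H(P)^{-w}\qquad\text{for infinitely many }P\in\cP_n .
\]
Bernik \cite{B80} proved Sprind\v zuk's conjecture that this set is Lebesgue null for
$w>n+1-k$. The following finer statement is the polynomial case of results of
Beresnevich, Bernik \& Budarina \cite{BBB}, who deal with systems of linear forms on
arbitrary analytic non-degenerate manifolds.

\begin{thmBBB}
If $\psi_1=\dots=\psi_k=\psi$, then $W_n(\Psi)$ has zero or full Lebesgue measure
according as $\sum_H H^{n-k}\psi(H)^k$ converges or diverges. Moreover,
\begin{equation}\label{lower}
\dimH W_{n,k}(w)\ \ge\ \frac{n+1}{w+1}\qquad\text{for}\quad w+1\ge\frac{n+1}{k}.
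\end{equation}
\end{thmBBB}

The problem of proving upper bounds that complement their lower bound is posed in
\cite[\S4]{BBB}. For polynomials it asks whether equality holds in \eqref{lower}, that
is, whether the Baker--Schmidt conjecture extends to several points. We know of no
earlier value of $\dimH W_{n,k}(w)$ with $k\ge2$ and $w+1>(n+1)/k$. We show that the
answer is yes for irreducible polynomials, and no in general.

Throughout, \emph{irreducible} means non-constant and irreducible in $\Z[X]$. Let
$W_n^\irr(\Psi)$ be the set of $\vx$ for which \eqref{main} has infinitely many
irreducible solutions $P\in\cP_n$. For $0<s\le k$ and $\ve\in[0,\infty)^k$ put
\[
\Theta_s:=\Big\{\theta\in[0,1]^k:\ \sum_i\theta_i=s\Big\},\qquad
\Phi_s(\ve):=\max_{\theta\in\Theta_s}\ \prod_{i=1}^k e_i^{\theta_i}.
\]
Thus $\Phi_s$ is Falconer's singular value function. Finally, let
\[
S_\Psi(s):=\sum_{H=1}^\infty H^n\,\Phi_s\Big(\frac{\Psi(H)}{H}\Big),\qquad
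s(\Psi):=\inf\{s\in(0,k]:S_\Psi(s)<\infty\},
\]
with $s(\Psi):=k$ if the series always diverges.

\begin{theorem}\label{Tirr}
Let $n\ge k\ge1$. If $0<s\le k$ and $S_\Psi(s)<\infty$, then
$\cH^s(W_n^\irr(\Psi))=0$. Furthermore, for every ball $B\subset\R^k$,
\[
\dimH\big(W_n^\irr(\Psi)\cap B\big)=s(\Psi).
\]
\end{theorem}

Evaluating $s(\Psi)$ for power functions gives the following.

\begin{corollary}
Let $\psi_i(H)=H^{-w_i}$, where $0\le w_1\le\dots\le w_k$ and $\sum_i(w_i+1)\ge n+1$.
Then
\[
\dimH W_n^\irr(\Psi)=\min_{1\le j\le k}\frac{n+1+\sum_{i<j}(w_j-w_i)}{w_j+1}.
\]
If all the $w_i$ equal $w$, this is $(n+1)/(w+1)$.
\end{corollary}

\begin{remark}
Theorem~\ref{Tirr} places no restriction on the decay of $\Psi$. For example, if
$n\ge k=2$ and $\Psi(H)=(H^{-w},e^{-H})$ with $w\ge0$, then the dimension is
$\min\{1,(n+1)/(w+1)\}$.
\end{remark}

We now drop irreducibility. When the dimension is close to $k$, this makes no difference.

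\begin{theorem}\label{Ttop}
Let $n\ge k\ge1$ and $s_*:=k-1+\frac{\lfloor n/2\rfloor+1}{n+1}$. If $s_*<s\le k$ and
$S_\Psi(s)<\infty$, then $\cH^s(W_n(\Psi))=0$. Hence $\dimH W_n(\Psi)=s(\Psi)$ whenever
$s(\Psi)\ge s_*$. In particular, \eqref{lower} is an equality when
$s_*\le (n+1)/(w+1)\le k$.
\end{theorem}

For smaller dimensions, polynomials with a repeated factor change the answer. Put
\[
\Delta_n:=\lfloor (n+1)^2/4\rfloor=\max_{m\in\N}\, m(n-m+1).
\]

\begin{theorem}\label{Tfail}
Let $n\ge k\ge2$ and let $B\subset\R^k$ be a ball.
\begin{itemize}
\item[(a)] If $n\ge4k-4$ and $w+1>(n+1)/(k-1)$, then
\[
\dimH\big(W_{n,k}(w)\cap B\big)>\frac{n+1}{w+1}.
\]
\item[(b)] If $n\ge6$ and $w+1\ge\Delta_n$, then
\[
\dimH W_{n,k}(w)=\frac{\Delta_n}{w+1}.
\]
If also $n\ge2k-2$, then $W_{n,k}(w)\cap B$ has the same dimension.
\end{itemize}
\end{theorem}

So for $n\ge4k-4$ the value $(n+1)/(w+1)$ is correct when it lies in $[s_*,k]$, where
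$s_*$ is roughly $k-\frac12$, and it is wrong whenever it is less than $k-1$. For the
product no such anomaly occurs.

\begin{theorem}\label{Tprod}
If $n\ge k\ge1$ and $w\ge n+1-k$, then
\[
\dimH W_{n,k}^\times(w)=k-1+\frac{n+1}{w+k}.
\]
\end{theorem}

\begin{remark}
We do not determine $\dimH W_{n,k}(w)$ between the ranges of Theorems~\ref{Ttop}
and~\ref{Tfail}(b). Our upper bounds are also specific to polynomials.
Theorem~\ref{Tfail} shows, however, that the lower bound of \cite{BBB} cannot be sharp
for all analytic non-degenerate curves.
\end{remark}

\begin{remark}
For $k=1$, repeated factors do not affect the dimension, although they can matter for
general dimension functions \cite{HSS}. Our proofs do not use \cite{B83}, \cite{B80} or
\cite{BBB}. The case $k=1$ of Theorem~\ref{Tprod} is Theorem~BSB, so we obtain a short
proof of it along the way.
\end{remark}

\section{A content estimate and the Mass Transference Principle}

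We first fix some notation. Let $\cH^s_\infty$ denote $s$-dimensional Hausdorff
content. If $\sum_h\cH^s_\infty(E_h)<\infty$, then $\limsup_h E_h$ has zero content and
so is $\cH^s$-null. We call this the Borel--Cantelli lemma. A \emph{separated box} is a
product $\vI=I_1\times\dots\times I_k$ of pairwise disjoint non-degenerate compact
intervals. Countably many separated boxes cover the points with distinct coordinates.

For polynomials of bounded degree, the height is comparable to the Mahler measure
\cite[Appendix~A]{Bug}. Therefore, uniformly for $x$ in a bounded set,
\begin{equation}\label{gelfond}
H(PQ)\asymp H(P)H(Q),\qquad
|P(x)|\asymp H(P)\prod_{P(\beta)=0}\min\{1,|x-\beta|\},
\end{equation}
where roots are counted with multiplicity.

For $\bt\in[0,\infty]^k$ let $c_s(\bt):=\min_{\theta\in\Theta_s}\sum_i\theta_i\tau_i$,
with $0\cdot\infty=0$. Thus $\Phi_s(2^{-\tau_1},\dots,2^{-\tau_k})=2^{-c_s(\bt)}$. If
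$\tau_1\le\dots\le\tau_k$, $j=\lceil s\rceil$ and $s^\circ:=s-j+1\in(0,1]$, then
\[
c_s(\bt)=\tau_1+\dots+\tau_{j-1}+s^\circ\tau_j .
\]
It follows that $c_s$ is continuous on $[0,\infty]^k$ and that, for $L>0$,
\begin{equation}\label{trunc}
c_s\big(\min\{\tau_1,L\},\dots,\min\{\tau_k,L\}\big)\ge\min\{c_s(\bt),\,s^\circ L\}.
\end{equation}
A box with sides $O(2^{-\tau_i})$ has content $O(2^{-c_s(\bt)})$, as one sees by
covering it with cubes of side $2^{-\tau_j}$.

\subsection{The two tools}

All our upper bounds for irreducible polynomials come from one estimate. It is proved
in \S\ref{Sproof}.

\begin{theorem}\label{Tcontent}
Let $n,k\ge1$, $0<s\le k$, $K\ge1$, and let $\vI$ be a separated box. For $h\in\N$ and
$\bt\in[0,\infty)^k$, let $E_n(h,\bt)$ be the set of $\vx\in\vI$ for which some
irreducible $P\in\cP_n$ satisfies
\[
2^{h-1}<H(P)\le2^h,\qquad |P(x_i)|\le K2^{h-\tau_i}\quad(1\le i\le k).
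\]
If $c_s(\bt)\ge(n+1)h$, then
\[
\cH^s_\infty\big(E_n(h,\bt)\big)\ \ll\ 2^{(n+1)h-c_s(\bt)}+2^{-h/(2n)} .
\]
The implied constant depends only on $n,k,s,K$ and $\vI$.
\end{theorem}

The lower bounds come from the Mass Transference Principle for rectangles. For finite
constant exponents it is due to Wang \& Wu \cite{WW}. We need the extension to varying
and infinite exponents by Li, Liao, Velani, Wang \& Zorin \cite[Theorem~2.1]{LLVWZ},
which we state for Lebesgue measure on intervals.

\begin{thmMTP}
Let $\vI$ be a product of $k$ compact intervals and let $\mathbf y_1,\mathbf y_2,\dots\in\vI$.
Let $r_j>0$ tend to $0$, let $v_{i,j}>0$ tend to $v_i\in(0,\infty]$ as $j\to\infty$, and
let $u_i$ be real numbers with $0<u_i\le v_i$. Suppose that
$\limsup_j\prod_iB(y_{j,i},r_j^{u_i})$ has full Lebesgue measure in $\vI$. Then the
dimension of $\vI\cap\limsup_j\prod_iB(y_{j,i},r_j^{v_{i,j}})$ is at least
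\begin{equation}\label{mtp}
\min\Big\{\#\mathcal L,\ \min_{l\in\mathcal L}\frac1{v_l}\sum_{i=1}^k
\big(\min\{u_i,v_l\}+(v_l-v_i)_+\big)\Big\},\qquad \mathcal L:=\{i:v_i<\infty\}.
\end{equation}
\end{thmMTP}

\subsection{Proof of Theorem~\ref{Tirr} modulo Theorem~\ref{Tcontent}}

\subsubsection{The upper bound}

Suppose that $S_\Psi(s)<\infty$ and fix a separated box $\vI$. Put
$\tau_i(h):=h-\log_2\psi_i(2^{h-1})$, which is positive for large $h$. By monotonicity,
\[
W_n^\irr(\Psi)\cap\vI\subset\limsup_{h\to\infty}E_n(h,\bt(h))
\qquad\text{and}\qquad
\sum_h2^{(n+1)h-c_s(\bt(h))}<\infty .
\]
In particular $c_s(\bt(h))\ge(n+1)h$ for large $h$. Theorem~\ref{Tcontent} and
Borel--Cantelli give $\cH^s(W_n^\irr(\Psi)\cap\vI)=0$.

It remains to treat points with exactly $k'<k$ distinct coordinates. They lie in finitely
many $k'$-dimensional subspaces, so we may assume that $s\le k'$. Keep one index from
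each group of equal coordinates. Discarding the other entries of $\Psi$ does not increase
$\Phi_s$, so the argument above applies in $\R^{k'}$. This proves the first assertion of
the theorem, and with it $\dimH W_n^\irr(\Psi)\le s(\Psi)$. \qed

\medskip

We record a second consequence of Theorem~\ref{Tcontent} for later use. Given $\vx$, let
\[
\ve(P):=\big(|P(x_1)|/H(P),\dots,|P(x_k)|/H(P)\big).
\]
Then $e_i(P)\ll1$, and $e_i(PQ)\asymp e_i(P)e_i(Q)$ by \eqref{gelfond}.

\begin{lemma}\label{Lae}
Let $s=k-1+\delta$ with $0<\delta\le1$. For $\cH^s$-almost every $\vx\in\R^k$, the
coordinates of $\vx$ are distinct and transcendental, and for all $d\ge1$ and
$\varepsilon>0$ we have
\begin{align}
\Phi_s(\ve(P))&\gg H(P)^{-d-1-\varepsilon}&&\text{for all irreducible }P\in\cP_d,\label{ae1}\\
e_1(P)\cdots e_k(P)&\gg H(P)^{-(d+1+\varepsilon)/\delta}&&\text{for all }P\in\cP_d.\label{ae2}
\end{align}
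The implied constants may depend on $\vx$, $s$, $d$ and $\varepsilon$.
\end{lemma}

\begin{proof}
Points with a repeated or an algebraic coordinate lie in countably many hyperplanes, so
we discard them. Fix $d$, $0<\varepsilon<1$ and a separated box $\vI$. Choose $K$ so that
$|P(x_i)|\le KH(P)$ for $\vx\in\vI$ and $P\in\cP_d$.

Suppose that $\Phi_s(\ve(P))<H(P)^{-d-1-\varepsilon}$ for an irreducible $P\in\cP_d$ with
$2^{h-1}<H(P)\le2^h$ and $h$ large. Let $\tau_i$ be the largest integer not exceeding
$\lceil(d+2)/\delta\rceil h$ for which $|P(x_i)|\le K2^{h-\tau_i}$. By \eqref{trunc},
$c_s(\bt)\ge(d+1+\varepsilon/2)h$. There are $O(h^k)$ possible vectors $\bt$, so by
Theorem~\ref{Tcontent} these $\vx\in\vI$ form a set of content
$O\big(h^k(2^{-\varepsilon h/2}+2^{-h/(2d)})\big)$. By Borel--Cantelli, almost every $\vx$
admits only finitely many such $P$. Since $P(x_i)\ne0$, this gives \eqref{ae1}.

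Every $\theta\in\Theta_s$ has all its entries at least $\delta$. Hence
$\Phi_s(\ve(P))\ll(e_1(P)\cdots e_k(P))^\delta$, and \eqref{ae2} follows for irreducible
$P$. It extends to all $P\in\cP_d$ by factorisation and \eqref{gelfond}.
\end{proof}

\subsubsection{The lower bound}

The full measure hypothesis of Theorem~MTP is supplied by the next lemma. Its proof uses
the construction of Eisenstein polynomials due to Davenport \& Schmidt \cite{DS}; see
also \cite{BBG}.

\begin{lemma}\label{Lconj}
Let $n\ge k\ge1$ and let $u_1,\dots,u_k>0$ satisfy $\sum_iu_i<n+1$. For Lebesgue almost
every $\vx\in\R^k$ and all sufficiently large real $H$, there is an irreducible $P$ of
degree $n$ with $H(P)\le H$ and with real roots $\alpha_1,\dots,\alpha_k$ such that
$|x_i-\alpha_i|<H^{-u_i}$ for all $i$.
\end{lemma}

\begin{proof}
Let $\vx$ be as in Lemma~\ref{Lae} with $\delta=1$. Choose $u_i'>u_i$ with
$\sum_iu_i'=n+1$, and then $\varepsilon>0$ with $u_i'>(1+3n\varepsilon)u_i$ for all $i$.
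Put $Q:=H^{1/(1+3n\varepsilon)}$. Let $\mathcal C$ be the convex body of real polynomials
$A$ of degree at most $n$ with
\[
H(A)\le Q,\qquad |A(x_i)|\le Q^{1-u_i'}\quad(1\le i\le k).
\]
The $k$ evaluations are linearly independent, so $\mathcal C$ has volume $\gg1$.

If $P\in\cP_n$ lies in $\lambda\mathcal C$, then \eqref{ae2} gives
\[
(\lambda Q)^{k-n-1-\varepsilon}\le H(P)^{k-n-1-\varepsilon}\ll\prod_i|P(x_i)|
\le\lambda^kQ^{k-n-1}.
\]
Thus the first minimum of $\mathcal C$ is $\gg Q^{-\varepsilon}$. By Minkowski's second
theorem, its last minimum is $\ll Q^{n\varepsilon}$.

Put $L:=Q^{1+2n\varepsilon}$. By the bound on the last minimum, there is an integer
polynomial $P\equiv X^n+2\pmod 4$ of degree $n$ with
\[
P-L\prod_{i=1}^k(X-x_i)\in O(Q^{n\varepsilon})\,\mathcal C .
\]
For large $H$ we have $H(P)\le H$ and $|P(x_i)|\ll LQ^{-u_i'}$. Also $|P'|\gg L$ on a
fixed real neighbourhood of each $x_i$. So $P$ has a real root $\alpha_i$ with
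$|x_i-\alpha_i|\ll Q^{-u_i'}=o(H^{-u_i})$. By Eisenstein's criterion, $P$ divided by its
content is irreducible.
\end{proof}

We may assume that $s(\Psi)>0$. Let $0<s<s'<s(\Psi)$ and put
$t_i(H):=1-\log\psi_i(H)/\log H$. Since $\psi_i$ is bounded, $\liminf_H t_i(H)\ge1$. Since
$S_\Psi(s')=\infty$, we have $\liminf_Hc_{s'}(\mathbf t(H))\le n+1$. So there are integers
$H_\ell\to\infty$ with
\[
\mathbf t(H_\ell)\to\mathbf v\in[1,\infty]^k
\qquad\text{and}\qquad
U:=c_s(\mathbf v)<c_{s'}(\mathbf v)\le n+1 .
\]
In particular, at least $\lceil s\rceil$ of the $v_i$ are finite. As $0<U\le\sum_iv_i$,
we can choose $\lambda>0$ so that the numbers $u_i:=\min\{v_i,\lambda\}$ have sum $U$.

We claim that \eqref{mtp} is at least $s$. Let $v_l$ be finite. If $v_l\le\lambda$, then
each summand in \eqref{mtp} equals $v_l$, so the sum is $kv_l$. If $v_l>\lambda$, take
$\theta\in\Theta_s$ attaining $c_s(\mathbf v)$. The sum is then
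\[
U+\sum_i(v_l-v_i)_+\ \ge\ U+\sum_i\theta_i(v_l-v_i)=sv_l .
\]
This proves the claim.

Fix a separated box $\vI\subset B$. In order of increasing $\ell$, list the pairs
$(\ell,\boldsymbol\alpha)$ in which $\boldsymbol\alpha\in\vI$ consists of roots of one
irreducible $P\in\cP_n$ with $H(P)\le H_\ell$. By Lemma~\ref{Lconj}, the $\limsup$ of the
rectangles $\prod_iB(\alpha_i,H_\ell^{-u_i})$ has full measure in $\vI$. Apply Theorem~MTP
with $r=1/H_\ell$ to the rectangles
\[
\prod_{i=1}^k B\big(\alpha_i,\ c\,\psi_i(H_\ell)/H_\ell\big),
\]
where $c>0$ is a small constant. Their $\limsup$ meets $\vI$ in dimension at least $s$.

If $\vx\in\vI$ lies in such a rectangle, the mean value theorem gives
$|P(x_i)|<\psi_i(H_\ell)\le\psi_i(H(P))$ for all $i$. A point of the $\limsup$ set
involves infinitely many different $P$, unless it is one of the countably many centres.
Hence $\dimH(W_n^\irr(\Psi)\cap B)\ge s$, and we let $s\to s(\Psi)$. \qed

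\section{Application to reducible polynomials}

\subsection{Proof of Theorem~\ref{Tprod}}

If $\vx\in W^\times_{n,k}(w)$, then $e_1(P)\cdots e_k(P)<H(P)^{-w-k}$ for infinitely many
$P\in\cP_n$. By \eqref{ae2}, the set is $\cH^{k-1+\delta}$-null whenever
$(n+1)/(w+k)<\delta\le1$. This gives the upper bound, which is trivial if $w+k=n+1$.

For any $w'>w+k-1$, the set contains $\R^{k-1}\times W_{n,1}(w')$. By Theorem~\ref{Tirr},
this product has dimension at least $k-1+(n+1)/(w'+1)$. Now let $w'\to w+k-1$. \qed

\subsection{Proof of Theorem~\ref{Ttop}}

Write $s=k-1+\delta$, so that $(\lfloor n/2\rfloor+1)/\delta<n+1$. By Theorem~\ref{Tirr},
$\cH^s$-almost every $\vx$ lies outside $W_n^\irr(\Psi)$ and satisfies Lemma~\ref{Lae}.
We show that for such $\vx$ the system \eqref{main} has finitely many solutions.

Convergence and monotonicity give $\Phi_s(\Psi(H)/H)\ll H^{-n-1}$. So every solution
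satisfies
\begin{equation}\label{sol}
\Phi_s(\ve(P))\ll H(P)^{-n-1}.
\end{equation}
Write $P=cP_1\cdots P_l$ with $c\in\Z$ and irreducible $P_j$, where $P_1$ has the largest
degree.

Suppose that $l\ge2$. Then $\deg P_1\le n-1$ and $\deg P_j\le\lfloor n/2\rfloor$ for
$j\ge2$. Using the $\theta$ that attains $\Phi_s(\ve(P_1))$, and then \eqref{ae1} and
\eqref{ae2}, we find that
\begin{align*}
\Phi_s(\ve(P))&\gg\Phi_s(\ve(P_1))\prod_{j\ge2}\prod_{i=1}^ke_i(P_j)\\
&\gg H(P_1)^{-n-\varepsilon}\prod_{j\ge2}H(P_j)^{-(\lfloor n/2\rfloor+1+\varepsilon)/\delta}
\ \gg\ H(P)^{-n-1+\varepsilon}
\end{align*}
for small enough $\varepsilon>0$. By \eqref{sol}, $H(P)$ is bounded.

If $l=1$, then $P_1$ is itself a solution, since the $\psi_i$ are non-increasing. So there
are finitely many possibilities for $P_1$. Hence for $l\le1$ the positive number
$\Phi_s(\ve(P))$ takes finitely many values, and \eqref{sol} again bounds $H(P)$.

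This proves the statement on measure. The statements on dimension follow from it and from
the inclusion $W_n^\irr(\Psi)\subset W_n(\Psi)$. \qed

\subsection{Proof of Theorem~\ref{Tfail}}

In this subsection $\tau:=w+1$.

\subsubsection{The lower bound}

We let $x_1$ be extremely close to a rational number of small height, and we use the
corresponding linear factor several times. This factor costs almost nothing in height, yet
it allows a much longer side in the first coordinate.

\begin{proposition}\label{Plower}
Let $k\ge2$, $2\le m\le n-k+1$ and $\tau\ge(n+1)/(k-1)$. Put $b:=n-m+1$. Then for every
ball $B$,
\[
\dimH\big(W_{n,k}(w)\cap B\big)\ \ge\ \min\Big\{k-1,\ \frac{mb}{\tau},\
1-\frac1m+\frac b\tau\Big\}.
\]
\end{proposition}

\begin{proof}
Let $\gamma>0$ be small and put
\[
u_1:=\gamma,\quad v_1:=\frac{\tau+\gamma}{m},\qquad
u_i:=\frac{b\,(1-(m+1)\gamma)}{k-1},\quad v_i:=\tau+\gamma\quad(2\le i\le k).
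\]
Then $0<u_i\le v_i$ for all $i$. Fix a separated box $\vI\subset B$. List the pairs
$(H,\boldsymbol\alpha)\in\N\times\vI$ such that $\alpha_1$ is the root of a linear integer
polynomial $F$ with $H(F)\le H^\gamma$, and $\alpha_2,\dots,\alpha_k$ are roots of one
$R\in\cP_{n-m}$ with $H(R)\le H^{1-m\gamma}$.

Apply Lemma~\ref{Lconj} to $x_1$ in degree $1$, and to $(x_2,\dots,x_k)$ in degree
$n-m\ge k-1$. It shows that the $\limsup$ of the rectangles $\prod_iB(\alpha_i,H^{-u_i})$
has full measure in $\vI$.

Now suppose that $\vx\in\vI$ and $|x_i-\alpha_i|\le H^{-v_i}$ for all $i$. The polynomial
$P:=F^mR\in\cP_n$ satisfies $H(P)\ll H$ and $|P(x_i)|\ll H^{-w-\gamma}$ for all $i$. For
large $H$ this implies $|P(x_i)|<H(P)^{-w}$. So, apart from countably many points, the
$\limsup$ of these smaller rectangles in $\vI$ lies in $W_{n,k}(w)$.

We apply Theorem~MTP and let $\gamma\to0$. The term $l=1$ of \eqref{mtp} tends to
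$\min\{k-1,mb/\tau\}$, and each term with $l\ge2$ tends to $1-1/m+b/\tau$.
\end{proof}

For part (a) take $m=2$. The hypotheses give $n\ge4$, $\tau>4$ and $k-1>(n+1)/\tau$. Hence
each of $k-1$, $2(n-1)/\tau$ and $\frac12+(n-1)/\tau$ exceeds $(n+1)/\tau$.

For part (b) take $m=\lfloor(n+1)/2\rfloor$, which is allowed if $n\ge2k-2$. Then
$mb=\Delta_n\le\tau$, so the minimum in Proposition~\ref{Plower} is $\Delta_n/\tau$. For
the remaining values of $k$, note that $W_{n,k}(w)$ contains $(x,y,\dots,y)$ for every
$(x,y)\in W_{n,2}(w)$.

\subsubsection{The upper bound}

Let $n\ge6$ and $s_0:=\Delta_n/\tau\le1$. We work with $\vx$ in a fixed cube. Suppose that
$H=H(P)$ is large and $|P(x_i)|<H^{1-\tau}$, and let $\alpha$ be a root of $P$ nearest to
$x_i$. By \eqref{gelfond}, $|x_i-\alpha|\ll H^{-\tau/n}$, so $\alpha$ is bounded. Write
\[
P=F^mR,\qquad F(\alpha)=0,\quad R(\alpha)\ne0,\quad \deg F=d,\quad\deg R\le g:=n-md,
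\]
with $F$ irreducible and $R\in\Z[X]$. Every other root $\beta$ of $P$ satisfies
$|\alpha-\beta|\le2|x_i-\beta|$. Therefore
\[
|x_i-\alpha|\ll r(P,\alpha):=\min\bigg\{H^{-\tau/n},\
\Big(\frac{H^{1-\tau}}{|F'(\alpha)|^m|R(\alpha)|}\Big)^{1/m}\bigg\}.
\]
So the points $\vx$ belonging to $P$ are covered by $O(1)$ balls, each of radius
$O(r(P,\alpha))$ for some bounded root $\alpha$. It suffices to prove that
\begin{equation}\label{series}
\sum_{P,\alpha}r(P,\alpha)^s<\infty\qquad\text{for all }s>s_0 .
\end{equation}

Fix $m$, $d$ and powers of two $Y,Z\ge1$. Consider the block of terms with
$Y/2<H(F)\le Y$ and $Z/2<H(R)\le Z$, so that $H\asymp Y^mZ$. We have
\begin{equation}\label{liouville}
|F'(\alpha)|\gg Y^{2-d},\qquad |R(\alpha)|\gg Y^{-g}Z^{1-d}.
\end{equation}
The first bound is clear for $d=1$. For $d\ge2$ write $F=(X-\alpha)\widetilde F$ and use
\[
1\le|\operatorname{disc}F|=|F'(\alpha)|^2\,|\operatorname{disc}\widetilde F|
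\ll|F'(\alpha)|^2\,Y^{2d-4}.
\]
The second bound follows from $1\le|\Res(F,R)|\ll|R(\alpha)|\,Y^gZ^{d-1}$.

Put $\kappa:=s_0/m\le1$. Fix $\alpha$ and all coefficients of $R$ except the constant one.
Then $R(\alpha)$ runs through $O(Z)$ terms of an arithmetic progression with difference
$1$. At most two terms have real part in $(-1,1)$, and for these we use
\eqref{liouville}. Hence
\[
\sum_R|R(\alpha)|^{-\kappa}\ll Z^g\Big(Z^{1-\kappa}\log(2Z)+(Y^gZ^{d-1})^\kappa\Big).
\]
There are $O(Y^{d+1})$ pairs $(F,\alpha)$, and by \eqref{liouville}
\[
r(P,\alpha)^{s_0}\ll Y^{(d-1)s_0-\Delta_n}\,Z^{\kappa-\Delta_n/m}\,|R(\alpha)|^{-\kappa}.
\]
So the sum of $r(P,\alpha)^{s_0}$ over the block is
\[
\ll\ \log(2Z)\;Y^{d+1+(d-1)s_0+g\kappa-\Delta_n}
\Big(Z^{g+1-\Delta_n/m}+Z^{g+d\kappa-\Delta_n/m}\Big).
\]

The exponent of $Y$ is at most $d+n/m-\Delta_n\le2n-\Delta_n$, which is non-positive for
$n\ge6$. The exponents of $Z$ are also non-positive, because
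\[
m(g+1)\le m(n-m+1),\qquad m(g+d\kappa)\le mn-d(m^2-1)\le m(n-m+1).
\]
Since $r(P,\alpha)\le H^{-\tau/n}$, the block contributes
$O\big((Y^mZ)^{-(s-s_0)\tau/n}\log(2Z)\big)$ to \eqref{series}. This is summable over
powers of two $Y$ and $Z$, which completes the proof of Theorem~\ref{Tfail}. \qed

\section{Properties of the resultant}

Two coprime integer polynomials cannot both be very small in the same region, because
their resultant is at least $1$ in modulus. This observation is central to \cite{B83}. We
need a version that counts polynomials.

Identify the space $V_n$ of real polynomials of degree at most $n$ with the space of
binary forms of degree $n$. Recall the basic facts about the resultant of non-zero forms
$A$ and $B$. It vanishes exactly when they have a common zero in $\mathbb P^1(\C)$. It is
multiplicative in each argument and symmetric up to sign. It is homogeneous of degree
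$\deg A$ in the coefficients of $B$.

\begin{proposition}\label{Pnoether}
Let $\mathcal C\subset V_n$ be a symmetric convex body with $|\Res(A,A')|\le\mathcal R$
for all $A,A'\in\mathcal C$. If $\mathcal C$ contains two integer polynomials with
non-zero resultant, then
\[
\#(\mathcal C\cap\Z[X])\ll_n\mathcal R^{(n+1)/(2n)} .
\]
\end{proposition}

\begin{remark}
This is an arithmetic Noether inequality for the projective line, of the kind proved for
general arithmetic surfaces by Yuan \& Zhang \cite{YZ}. The lemma below is a lower bound
for a Chow weight in the sense of Mumford \cite{Mum}, and its proof adapts the filtration
argument of Xiao \cite{Xiao}. We give an elementary proof of the exact form that we use.
\end{remark}

\begin{lemma}\label{Lweight}
Let $P_1,\dots,P_r\in V_n$ be linearly independent forms with no common zero in
$\mathbb P^1(\C)$, and let $\mu_1\ge\dots\ge\mu_r\ge0$. Give the variables $a_l$ and $b_l$
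the weight $\mu_l$. Then the polynomial $\Res(\sum_la_lP_l,\sum_lb_lP_l)$ contains a
monomial of weight at least $\frac{2n}{n+1}\sum_l\mu_l$.
\end{lemma}

\begin{proof}
For a non-zero polynomial in these variables, let $\wt$ be the largest weight of its
monomials. It is additive on products. It does not increase when some variables are set
to zero, provided that the result is non-zero.

Let $F_i$ be a greatest common divisor of the forms $P_1,\dots,P_i$, with $F_1=P_1$ and
$F_r=1$. Put $d_i:=n-\deg F_i$. The forms $P_l/F_i$ with $l\le i$ are linearly independent
and of degree $d_i$. Hence
\[
0=d_1\le\dots\le d_r=n,\qquad d_i\ge i-1 .
\]
Let $A_i:=\sum_{l\le i}a_lP_l/F_i$ and $B_i:=\sum_{l\le i}b_lP_l/F_i$. The forms $P_l/F_j$
with $l\le j$ have no common zero, so $\Res(G,B_j)$ is a non-zero polynomial for every
non-zero form $G$. In particular $D(i,j):=\wt\Res(A_i,B_j)$ is defined. It is symmetric,
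and $D(1,1)=0$.

Let $i<i'$. Setting $a_{i+1}=\dots=a_{i'}=0$ turns $A_{i'}$ into $GA_i$, where
$G=F_i/F_{i'}$ has degree $d_{i'}-d_i$. Now $\Res(G,B_j)$ is homogeneous of that degree in
$b_1,\dots,b_j$, and each of these variables has weight at least $\mu_j$. Thus
\[
D(i',j)\ge D(i,j)+(d_{i'}-d_i)\mu_j .
\]
Using this with $j=i'$ and then with $j=i$, we get
\begin{equation}\label{step}
D(i',i')\ge D(i,i)+(d_{i'}-d_i)(\mu_i+\mu_{i'}).
\end{equation}

Put $D:=D(r,r)$. The case $(i,i')=(1,r)$ of \eqref{step} gives $D\ge n(\mu_1+\mu_r)$.
Adding the cases $i'=i+1$ gives
\[
D\ge\sum_{i<r}(d_{i+1}-d_i)(\mu_i+\mu_{i+1})\ge\sum_{i<r}(\mu_i+\mu_{i+1})
=2\sum_l\mu_l-(\mu_1+\mu_r).
\]
The second inequality follows by partial summation, since $d_{i+1}\ge i$ and the sequence
$\mu_i+\mu_{i+1}$ is non-negative and non-increasing. Therefore
$2\sum_l\mu_l\le(1+1/n)D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pnoether}]
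Let $\lambda_1\le\dots\le\lambda_r$ be those successive minima of $\mathcal C$ that are at
most $1$. Choose linearly independent integer polynomials $P_l\in\lambda_l\mathcal C$ and
put $\mu_l:=-\log\lambda_l$. A standard bound \cite{Henk} gives
\[
\#(\mathcal C\cap\Z[X])\ll_n(\lambda_1\cdots\lambda_r)^{-1}=\exp\Big(\sum_l\mu_l\Big).
\]
The span of the $P_l$ contains every integer point of $\mathcal C$. By hypothesis, then,
the $P_l$ have no common zero.

The polynomial in Lemma~\ref{Lweight} has integer coefficients. Substitute
$a_l/\lambda_l$ for $a_l$ and $b_l/\lambda_l$ for $b_l$. By the lemma, the resulting
polynomial has a coefficient of modulus at least $\exp\big(\frac{2n}{n+1}\sum_l\mu_l\big)$.
On the other hand, it is bounded by $r^{2n}\mathcal R$ on $[-1,1]^{2r}$, so all its
coefficients are $O_n(\mathcal R)$. The proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{Tcontent}}\label{Sproof}

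We sort the polynomials by the way their roots cluster around $x_1,\dots,x_k$. A cluster
enlarges the box on which $P$ is small. Proposition~\ref{Pnoether} will show that
irreducible polynomials with clusters are rare enough to make up for this.

\subsection{Preliminaries for the proof}

Choose $r_0\in(0,1]$ so that closed complex discs of radius $r_0$ centred in different
intervals $I_i$ are disjoint. Put $r_t:=2^{-t}r_0$ and $r_\infty:=0$. Let $A\in V_n$ be
non-zero and let $y\in I_1\cup\dots\cup I_k$. Denote by $N_t(A,y)$ the number of roots of
$A$ in the disc $|z-y|\le r_t$, counted with multiplicity. For $T\in\{0,1,\dots,\infty\}$
put
\[
\varphi_T(A,y):=\sum_{t=1}^TN_t(A,y),\qquad \|A\|_{y,T}:=\max_{|z-y|\le r_T}|A(z)| .
\]

\begin{lemma}\label{Lsize}
We have $\|A\|_{y,T}\asymp H(A)\,2^{-\varphi_T(A,y)}$.
\end{lemma}

\begin{proof}
Let $a$ be the leading coefficient of $A$. Comparing the supremum of $A(y+r_TX)$ on the
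unit disc with its Mahler measure gives
\[
\|A\|_{y,T}\asymp|a|\prod_{A(\alpha)=0}\max\{r_T,|y-\alpha|\}.
\]
If $\alpha$ lies in exactly $\nu$ of the discs $|z-y|\le r_t$ with $1\le t\le T$, then its
factor is $\asymp2^{-\nu}\max\{1,|\alpha|\}$. The numbers $\nu$ add up to $\varphi_T(A,y)$,
and $|a|\prod\max\{1,|\alpha|\}\asymp H(A)$.
\end{proof}

A \emph{profile} $\vN$ consists of integers $\rho_1,\dots,\rho_k\ge0$ and, for each $i$,
integers
\[
N_{i,1}\ge\dots\ge N_{i,\rho_i}\ge1,\qquad\text{with}\quad\sum_{i:\rho_i\ge1}N_{i,1}\le n .
\]
Put $\varphi_i(T):=\sum_{t\le T}N_{i,t}$ and extend it piecewise linearly to $[0,\rho_i]$.
It is concave, it vanishes at $0$, and its slopes lie in $[1,n]$.

We say that $P$ \emph{has profile $\vN$ at} $\vx\in\vI$ if $N_t(P,x_i)=N_{i,t}$ for all $i$
and all $1\le t\le\rho_i$. Let $\cP(\vN,h)$ be the set of irreducible $P$ of degree exactly
$n$, with $2^{h-1}<H(P)\le2^h$, that have profile $\vN$ at some point of $\vI$. Vectors are
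compared coordinatewise, and $|\eta|:=\sum_i\eta_i$.

\subsection{Counting polynomials with a given profile}

\begin{lemma}\label{Lcount}
Let $\eta$ be an integer vector with $0\le\eta\le\rho$, and put
$q:=\sum_i\sum_{t\le\eta_i}N_{i,t}^2$. Then
\[
\#\cP(\vN,h)\ll2^{|\eta|}\Big(1+2^{(n+1)(h-q/(2n))}\Big).
\]
\end{lemma}

\begin{proof}
Divide $\vI$ into $O(2^{|\eta|})$ boxes whose $i$-th side is at most $r_{\eta_i}$. Fix one
of them and a point $\mathbf y$ in it. We count those $P\in\cP(\vN,h)$ that have profile
$\vN$ at some point $\vx$ of this box.

For $T\le\eta_i$, the disc $|z-y_i|\le r_T$ lies in the disc $|z-x_i|\le2r_T$. Doubling a
disc increases the maximum of $|P|$ by a bounded factor. So by Lemma~\ref{Lsize} there is a
constant $K_1$ such that all these $P$ lie in the symmetric convex body
\[
\mathcal C:=\big\{A\in V_n:\ \|A\|_{y_i,T}\le K_12^{h-\varphi_i(T)}\ \text{ for }
1\le i\le k,\ 0\le T\le\eta_i\big\}.
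\]
We claim that
\begin{equation}\label{resbound}
|\Res(A,A')|\ll2^{2nh-q}\qquad\text{for all }A,A'\in\mathcal C .
\end{equation}

By continuity we may assume that $A$ and $A'$ have degree exactly $n$. Put
$M_{i,t}:=N_t(A,y_i)$ and $M'_{i,t}:=N_t(A',y_i)$. Let $\alpha$ be a root of $A$ and
$\alpha'$ a root of $A'$. Suppose that they lie together in exactly $\nu$ of the discs
$|z-y_i|\le r_t$ with $1\le t\le\eta_i$. These discs all have the same $i$, so
\[
|\alpha-\alpha'|\le2^{1-\nu}\max\{1,|\alpha|\}\max\{1,|\alpha'|\}.
\]
Multiplying over all pairs of roots gives
\begin{equation}\label{res1}
|\Res(A,A')|\ll H(A)^nH(A')^n\,2^{-\sum_i\sum_{t\le\eta_i}M_{i,t}M'_{i,t}} .
\end{equation}

Let $J:=h-\log_2H(A)+c$ and $J':=h-\log_2H(A')+c$, where $c$ is a large constant. By
Lemma~\ref{Lsize} and the definition of $\mathcal C$, we have $J,J'\ge0$ and
\[
\sum_{t\le T}(M_{i,t}-N_{i,t})\ge-J,\qquad\sum_{t\le T}(M'_{i,t}-N_{i,t})\ge-J'
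\qquad(T\le\eta_i).
\]
The sequences $M'_{i,t}$ and $N_{i,t}$ are non-negative and non-increasing in $t$. Their
first terms add up over $i$ to at most $n$; for $M'$ this holds because the discs are
disjoint. Partial summation therefore gives
\[
\sum_i\sum_{t\le\eta_i}(M_{i,t}-N_{i,t})M'_{i,t}\ge-nJ,\qquad
\sum_i\sum_{t\le\eta_i}(M'_{i,t}-N_{i,t})N_{i,t}\ge-nJ' .
\]
Adding these, we obtain $\sum_i\sum_{t\le\eta_i}M_{i,t}M'_{i,t}\ge q-nJ-nJ'$. Together with
\eqref{res1} this proves \eqref{resbound}.

If our box accounts for more than two polynomials, then two of them do not agree up to
sign. Being irreducible of degree $n$, they have non-zero resultant. By
Proposition~\ref{Pnoether} and \eqref{resbound}, the box then accounts for
$O(2^{(n+1)(h-q/(2n))})$ polynomials.
\end{proof}

\subsection{Summing over profiles}

We make two reductions. First, it suffices to treat polynomials of degree exactly $n$. The
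same result for a smaller degree has a weaker hypothesis and a stronger conclusion.
Second, replacing each $\tau_i$ by $\min\{\tau_i,(n+2)h/s^\circ\}$ enlarges $E_n(h,\bt)$.
By \eqref{trunc}, it preserves the hypothesis and adds at most $2^{-h}$ to the required
bound. So we may assume that $\tau_i\ll h$.

Let $\vx\in E_n(h,\bt)$, with associated polynomial $P$. Lemma~\ref{Lsize} with $T=\infty$
gives
\[
\varphi_\infty(P,x_i)\ge\tau_i':=\max\{0,\tau_i-c_0\}
\]
for a constant $c_0$. Let $\rho_i$ be the least integer with
$\varphi_{\rho_i}(P,x_i)\ge\tau_i'$. The numbers $N_t(P,x_i)$ with $t\le\rho_i$ form a
profile satisfying
\begin{equation}\label{adm}
\tau_i'\le\varphi_i(\rho_i)<\tau_i'+n\qquad(1\le i\le k).
\end{equation}
If $\rho_i\ge1$, then $x_i$ is within $r_{\rho_i}$ of a root of $P$. So the points at which
a given $P$ has a given profile lie in at most $n^k$ boxes with sides $O(2^{-\rho_i})$.
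Consequently
\begin{equation}\label{sum}
\cH^s_\infty\big(E_n(h,\bt)\big)\ll\sum_{\vN}\#\cP(\vN,h)\,2^{-c_s(\rho)},
\end{equation}
where the sum runs over the profiles satisfying \eqref{adm}.

For such a profile let $b_i:=\#\{t\le\rho_i:N_{i,t}\ge2\}$, so that $\varphi_i$ has slope
$1$ on $[b_i,\rho_i]$. For real vectors $0\le\eta\le\rho$ put
$f(\eta):=\sum_i\varphi_i(\eta_i)$. If $\eta\le b$ is an integer vector, then $q\ge2f(\eta)$
in Lemma~\ref{Lcount}. Hence
\begin{equation}\label{count}
\#\cP(\vN,h)\ll2^{|\eta|}\Big(1+2^{(n+1)(h-f(\eta)/n)}\Big)\qquad(0\le\eta\le b).
\end{equation}

By \eqref{adm}, a profile is determined up to $O(1)$ choices by the numbers
$\#\{t:N_{i,t}\ge j\}$ for $1\le i\le k$ and $2\le j\le n$. Each of these is at most $f(b)$.
So there are $O((a+1)^{kn})$ profiles with $f(b)=a$. Since $f(b)\ll h$, there are
$O(h^{kn})$ profiles in all. We split \eqref{sum} into two parts.

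\medskip\noindent\emph{Case 1: $f(b)\le nh$.} \ We have
$\rho_i=\varphi_i(\rho_i)-(\varphi_i(b_i)-b_i)$, where $\varphi_i(b_i)-b_i\ge0$. By
\eqref{adm},
\[
c_s(\rho)\ge c_s(\bt)-\big(f(b)-|b|\big)-O(1).
\]
Taking $\eta=b$ in \eqref{count}, we get
\[
\#\cP(\vN,h)\,2^{-c_s(\rho)}\ll2^{(n+1)h-c_s(\bt)}\,2^{-f(b)/n}.
\]
The series $\sum_a(a+1)^{kn}2^{-a/n}$ converges. So these profiles contribute
$O(2^{(n+1)h-c_s(\bt)})$ to \eqref{sum}.

\medskip\noindent\emph{Case 2: $f(b)>nh$.} \ Choose $\theta\in\Theta_s$ attaining
$c_s(\rho)$ and put $\sigma_i:=\theta_i\rho_i$, so that $|\sigma|=c_s(\rho)$. By concavity,
\eqref{adm} and the hypothesis of the theorem,
\[
f(\sigma)\ge\sum_i\theta_i\varphi_i(\rho_i)\ge c_s(\bt)-O(1)\ge(n+1)h-O(1).
\]
Let $\eta^0_i:=\min\{b_i,\lfloor\sigma_i\rfloor\}$. Join $0$ to $b$ by a chain of integer
vectors that passes through $\eta^0$ and raises one coordinate by $1$ at each step. Let
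$\eta$ be the first vector in the chain with $f(\eta)\ge nh$. Then $f(\eta)<nh+n$. Using
\eqref{count}, we see that
\begin{equation}\label{case2}
\#\cP(\vN,h)\ll2^{|\eta|}\qquad\text{and}\qquad f(\sigma)-f(\eta)\ge h-O(1).
\end{equation}

We claim that $|\sigma|-|\eta|\ge h/n-O(1)$. If $\eta\le\eta^0$, then $\eta\le\sigma$, and
the claim follows from \eqref{case2} because all slopes are at most $n$. Otherwise
$\eta\ge\eta^0$, and we check that
\begin{equation}\label{slope}
\varphi_i(\sigma_i)-\varphi_i(\eta_i)\le\sigma_i-\eta_i+n\qquad(1\le i\le k).
\end{equation}
\begin{itemize}
\item If $\sigma_i\le\eta_i$, this holds because the slopes are at least $1$.
\item If $\sigma_i>\eta_i=b_i$, it holds because the slope on $[b_i,\rho_i]$ is $1$.
\item If $\sigma_i>\eta_i$ and $\eta_i<b_i$, then $\eta_i\ge\eta_i^0=\lfloor\sigma_i\rfloor$.
So $\sigma_i-\eta_i<1$, and the left side of \eqref{slope} is at most $n$.
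\end{itemize}
Summing \eqref{slope} and using \eqref{case2} gives $|\sigma|-|\eta|\ge h-O(1)$, which
proves the claim.

Each profile in Case~2 therefore contributes $O(2^{|\eta|-|\sigma|})=O(2^{-h/n})$ to
\eqref{sum}. Their total is $O(h^{kn}2^{-h/n})=O(2^{-h/(2n)})$. Together with Case~1, this
completes the proof of Theorem~\ref{Tcontent}. \qed

\end{document}
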